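# Renormalization of fractional moments for DNA denaturation and wetting: exact large deviation properties of the free energy in the critical region

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the disordered Poland–Scheraga (wetting) model with loop exponent $c>1$, in the regime where disorder shifts the critical point. At criticality, we prove that the growth rate $\lambda(q)$ of the $q$-th moment of the partition function vanishes for $q\le 1/c$ and then rises with the essential singularity $\ln\lambda(q)\sim-2/(cq-1)$. A small free-energy density $x$ has the large deviation rate $(x/c)[1+(2+o(1))/\ln(1/x)]$. The constant 2 is universal. Both laws extend to the two sides of the transition through one explicit scaling function. At distance $v$ inside the delocalized phase, the tail index of the partition function is $1/c+v^{1/2+o(1)}$.

## I. Introduction

A polymer that gains energy at its contacts with a line, and pays a logarithmic entropy cost for each loop, models both DNA denaturation and wetting [1]. For random contact energies, it is known when disorder displaces the transition [2–5], and that the transition becomes continuous [6]. The disordered critical point is believed to be governed by rare attractive segments [7]. Rare samples are measured by the moments of the partition function and by the large deviations of the free energy. Three lines of work bear on these quantities:

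(i) Monthus [8] computed them within a Strong Disorder Renewal approximation. It predicts a correlation length $\ln\xi\propto|T-T_c|^{-1}$. At criticality it predicts exponential growth of every positive moment, with $\lambda(q)\propto q^{1/A}$ for small $q$ and a non-universal $A$. It also predicts that the tail index of the delocalized partition function vanishes at the transition.

(ii) Hierarchical renormalizations [7,9] lead instead to a Berezinskii–Kosterlitz–Thouless (BKT) flow. For the Derrida–Retaux recursion and its variants, this picture is now largely proved on both sides of the transition [10–13]. These theorems concern recursions on trees and do not cover the polymer.

(iii) Junk and Lacoin [14] studied the same question for the directed polymer in dimension $d\ge3$. At its critical point, and at distance $\varepsilon$ above the critical moment, they bound the growth rate between $e^{-C|\ln\varepsilon|/\varepsilon}$ and $\exp(-e^{\sqrt{|\ln\varepsilon|}/C})$. Along a subsequence they improve the upper bound to $e^{-1/(C\varepsilon)}$. Their bounds on the exponent of the tail index are $1/3$ and $1$.

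Here we solve the problem for the Poland–Scheraga model itself, at any fixed disorder that shifts the critical point. At criticality we obtain

$$\lambda(q)=0\quad(q\le 1/c),\qquad \lambda(q)=\exp\Big[-\frac{2+o(1)}{cq-1}\Big]\quad(q\downarrow 1/c),\tag{1}$$

and we determine the crossover to both phases.

Section II defines the model and states the results. Section III treats the tails of partition functions. Section IV sets up a renormalization of fractional moments, whose continuum limit is solved in Section V. The critical point is treated in Section VI and the two phases in Section VII. Section VIII compares the results with [8], and Section IX concludes. The Appendix provides the initial condition of the renormalization.

## II. Model and notations

### A. Partition function

Loops have weight $\Omega(l)=l^{-c}$ with $c>1$. Contacts have weights $w_n=e^{h+\epsilon_n/T}$, with i.i.d. energies $\epsilon_n$. We fix $T$ and cross the transition by varying $h$. Set $Z_0=1$ and

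$$Z_n=\sum_{K\ge1}\ \sum_{0=n_0<\dots<n_K=n}\ \prod_{k=1}^K\Omega(n_k-n_{k-1})\,w_{n_k},\qquad Z(L)=\sum_{n=0}^LZ_n .\tag{2}$$

Thus $Z(L)$ is the free-end partition function of [8]. With primes denoting independent shifted copies,

$$Z_{n+m}\ge Z_nZ'_m,\qquad Z(L+L')\le Z(L)Z'(L').\tag{3}$$

The second inequality holds because shortening the loop that passes over $L$ increases its weight.

### B. Contact energies and phase transition criterion

We make two assumptions. The first is:

**(A1)** $\mathbb E|\epsilon|<\infty$, and either $\mathbb Ew<\infty$, or $\mathbb P(w>y)\asymp y^{-\mu}$ at infinity with $1/c<\mu\le1$.

The free energy $f=\lim L^{-1}\ln Z(L)$ then exists almost surely by (3). It vanishes exactly for $h\le h_c$, with $h_c$ finite. The second assumption is that the annealed model is localized there:

**(A2)** At $h=h_c$, one has $\mathbb Ew\,\sum_l\Omega(l)>1$.

For Gaussian energies, for example, (A2) holds at every $T$ when $c\ge3/2$ [3–5], and at low $T$ for every $c>1$ [2]. For the exponential energies of width $W$ used in [8], both assumptions are automatic when $W/c<T\le W$, since $\mu=T/W$ and $\mathbb Ew=\infty$.

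### C. Moments and large deviations

Throughout, the order of a moment is written $q=(1+p)/c$. Put $q_0=1/(2c)$. Fix $q_1=(1+p_1)/c<1$ with $0<p_1\le1/2$, and with $q_1<\mu$ in the second case of (A1). For $0<q\le q_1$,

$$\lambda(q)=\lim_L\frac{\ln\mathbb EZ(L)^q}{L}=\inf_L\frac{\ln\mathbb EZ(L)^q}{L}=\sup_n\frac{\ln\mathbb EZ_n^q}{n}.\tag{4}$$

This follows from (3), from $Z_L\le Z(L)\le(L+1)\max_{n\le L}Z_n$, and from $Z_n\ge n^{-c}w_n$.

Being both an infimum and a supremum of continuous functions, $\lambda$ is continuous in $(q,h)$. It is convex in $q$. By Hölder's inequality, $\lambda(q)/q$ is nondecreasing in $q$, is at least $f$, and is jointly convex in $(1/q,h)$.

It is convenient to invert $\lambda$. For $t\le\infty$ define

$$b(t)=\sup\{p\le p_1:\ \lambda(q)\le q\,e^{-t}\},\tag{5}$$

with $\sup\emptyset=-1$. This function is nonincreasing in $t$ and $h$, and $1/(1+b(t))$ is convex in $h$. The upper large deviation rate is

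$$I(x)=-\lim_L L^{-1}\ln\mathbb P\big(\ln Z(L)\ge xL\big).$$

### D. Results

**Theorem 1.** Assume (A1) and (A2). At $h=h_c$, Eq. (1) holds, and

$$I(x)=\frac xc\Big[1+\frac{2+o(1)}{\ln(1/x)}\Big]\qquad(x\downarrow0).\tag{6}$$

For $h\le h_c$ let $q_*=\sup\{q:\lambda(q)=0\}$. Near $h_c$, measure the distance to criticality by

$$\Delta(h)=-(cq_*-1)^2\quad(h\le h_c),\qquad \Delta(h)=\frac{\pi^2}{[\ln\lambda(1/c)]^2}\quad(h>h_c).\tag{7}$$

For $z<4\pi^2$ let $\mathcal B(z)=\sqrt z\cot(\sqrt z/2)$. Thus $\mathcal B(0)=2$, and $\mathcal B(z)=\sqrt{-z}\coth(\sqrt{-z}/2)$ for $z<0$.

**Theorem 2.** Assume (A1) and (A2). If $h\to h_c$ and $t\to\infty$ with $t^2\Delta(h)\to z<4\pi^2$, then

$$t\,b(t)\to\mathcal B(z),\qquad I(e^{-t})=\frac{e^{-t}}c\Big[1+\frac{\mathcal B(z)+o(1)}t\Big].\tag{8}$$

Moreover $|\Delta(h)|=|h-h_c|^{1+o(1)}$. For $h\le h_c$ near $h_c$, the moment $\mathbb EZ(\infty)^q$ is finite exactly when $q<q_*$, and

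$$q_*=1/c+(h_c-h)^{1/2+o(1)}\qquad(h\uparrow h_c).$$

Below, $C$ denotes constants that may depend on $c$ and on the disorder law.

## III. Statistics of the rare segments

### A. A strategy in each sample

Cut the line into cells $(k\ell,(k+1)\ell]$ and put $t=\ln\ell$. A *string* is a non-empty finite set of contacts. Its weight is the product of its $w_n$ and of the weights of its internal loops. Let $X_k$ be $\ell^{-c}$ times the total weight of the strings inside cell $k$. These variables are i.i.d., and we write

$$g(p,t)=\mathbb EX^q .$$

We use a rare-stretch strategy, as in [6]. From the current cell, jump to the first of the next $n$ cells in which $X>y$. A jump of $d$ cells multiplies the weight by at least $X(d+1)^{-c}$. Successive factors are i.i.d., and $m$ jumps stay within $[1,mn\ell]$. With $a=\mathbb P(X>y)$, letting $m\to\infty$ gives

$$\mathbb E[X^q;X>y]\sum_{d=1}^n\frac{(1-a)^{d-1}}{(d+1)^{1+p}}\le e^{\lambda(q)n\ell}.\tag{9}$$

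With $n=\infty$, the law of large numbers and Jensen's inequality give $f>0$ as soon as $a>0$ and $\ln y>c\ln(1+1/a)$. So $f=0$ forces $\mathbb P(X>y)\le2y^{-1/c}$ for all $\ell$ and $y$. Since $Z(\ell)\le1+\ell^cX_0$, this gives $\lambda(q)=0$ for $q<1/c$, and by continuity for $q=1/c$. Conversely $f\le c\lambda(1/c)$. Hence

$$b(\infty)\ge0\iff h\le h_c.\tag{10}$$

Now let $H\ge1$, $0\le p\le1/H$ and $p\le b(t+H)$. Then

$$\mathbb E[X^q;X>e^{cH}]\le C/H.\tag{11}$$

Indeed, (9) with $n=1$ and $y=0$ gives $g\le C$, which settles bounded $H$. For large $H$, take $y=e^{cH}$ and $n=\lfloor e^{H/2}\rfloor$. Then $a\le Ce^{-H}$, the sum in (9) is at least $H/C$, and the right side is at most $e$.

Splitting the expectation at $X=e^{cH}$ gives, under the same conditions,

$$g(p,t)\le e\,g(0,t)+C/H.\tag{12}$$

At $h=h_c$ the same splitting gives, for $H\ge2$,

$$g(0,t)\le e\,g(-1/H,t)+C/H.\tag{13}$$

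### B. Partition function with an exponential cutoff

Let $\tilde Z_n=Z_n\exp(-ne^{-t})$ and $R_t=\sum_n\tilde Z_n$, so that $R_\infty=Z(\infty)$. The next lemma is a uniform estimate of Kesten type [15]. The use of overshoot times follows the approach of Junk and Lacoin to directed polymers [16].

**Lemma 1.** Let $h$ be close to $h_c$ and let $t\le\infty$ be large. If $b(t)<p\le p_1$, then $\mathbb ER_t^q=\infty$. If $-1/2\le p\le b(t)$, then

$$\frac1{C(b(t)-p)}\le\mathbb ER_t^q\le\frac C{b(t)-p},\tag{14}$$

where the lower bound requires $b(t)<p_1$.

*Proof.* The first claim follows from (4).

*Upper bound.* Put $\hat q=(1+b(t))/c$, so that $\mathbb E\tilde Z_n^{\hat q}\le1$ by (4). For $y\ge1$, restart the polymer $m$ times at its first passage above $y$. This gives

$$\mathbb P(\max_{n\le n_0}\tilde Z_n>y)^m\le\mathbb P(\max_{n\le mn_0}\tilde Z_n>y^m)\le(mn_0+1)y^{-m\hat q}.$$

Therefore $\zeta(y):=\mathbb P(\sup_n\tilde Z_n>y)\le y^{-\hat q}$.

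By (A2), $\mathbb EZ_k>1$ for some $k$ at $h_c$. So there are $M$ and $a_0>1$ with $\mathbb E\min(\tilde Z_k,M)\ge a_0$, uniformly for $h$ near $h_c$ and $t$ large.

Fix a residue $r$ modulo $k$. Let $Y_j=\min(\tilde Z_{r+jk},My)$, and let $\nu$ be the first $j$ with $\tilde Z_{r+jk}>y$. For $j<\nu$, the conditional mean of $Y_{j+1}$ is at least $a_0Y_j$. Hence

$$(a_0-1)\,\mathbb E\sum_{j<\min(\nu,J)}Y_j\le My\,\zeta(y)+\mathbb E[Y_J;\nu>J].$$

The right side is bounded in $J$. Its last term is therefore summable in $J$, and tends to zero. Summing over $r$ gives $\mathbb E[R_t;\sup\tilde Z_n\le y]\le Cy\zeta(y)$. Thus $\mathbb P(R_t>y)\le Cy^{-\hat q}$, which yields the upper bound.

*Lower bound.* Write $S_n=\sum_{j\le n}\tilde Z_j=S_{n-1}(1+a_nw_n)$, where $a_n\in[0,1]$ depends only on the earlier weights. Let $\nu_y$ be the first time at which $S_n>y\ge1$. For $\hat q<q'\le q_1$, the argument of (3) gives

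$$\mathbb ES_L^{q'}\le y^{q'}+\mathbb E[S_{\nu_y}^{q'};\nu_y<\infty]\ \mathbb ES_L^{q'} .$$

Since $\mathbb ES_L^{q'}\to\infty$, we must have $\mathbb E[S_{\nu_y}^{q'};\nu_y<\infty]\ge1$. Integrate this against $\eta y^{-1-\eta}dy$ on $[1,\infty)$, with $\eta=q'-q$:

$$1\le\mathbb E\sum_nS_n^{q'}(S_{n-1}^{-\eta}-S_n^{-\eta})\le\eta\,\mathbb E\sum_nS_{n-1}^q(1+a_nw_n)^{q_1}\ln(1+a_nw_n).$$

Under (A1), both $\mathbb E[(1+aw)^{q_1}\ln(1+aw)]$ and $\mathbb E[(1+aw)^{q_0}-1]$ are of the order of $\mathbb E\min(1,aw)$, uniformly in $a\in[0,1]$. The right side is thus at most

$$C\eta\,\mathbb E\sum_n(S_n^q-S_{n-1}^q)\le C\eta\,\mathbb ER_t^q.$$

Let $q'\downarrow\hat q$. ∎

## IV. Renormalization of the fractional moments

### A. Renormalized weights

An *$\ell$-string* is a string whose loops have length at most $\ell$. It cannot skip a cell. We define three families of weights.

- For $j\le k$, $X_{j,k}$ is $\ell^{-c}$ times the weight of the $\ell$-strings that begin in cell $j$ and end in cell $k$. Thus $X_{k,k}=X_k$.
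- For $j<k$, $V_{j,k}$ is the weight of the $\ell$-strings that begin at the last site of cell $j$, whose $w$ is omitted, and end in cell $k$. We set $V_{k,k}=1$.
- $m_0=Z(\ell)$, and $m_k=V_{-1,k}$ for $k\ge1$.

Cutting at the last contact in cell $i$, as in (3), gives for $j\le i\le k$

$$X_{j,k}\le X_{j,i}V_{i,k},\qquad V_{j,k}\le V_{j,i}V_{i,k},\tag{15}$$

with independent factors. Besides $g$, we follow the quantities

$$G=\sum_{k\ge0}\mathbb EX_{0,k}^q,\quad G_1=\sum_{k\ge0}k\,\mathbb EX_{0,k}^q,\quad u=\mathbb Em_0^q,\quad U=\sum_{k\ge0}\mathbb Em_k^q,\quad \rho=\frac1u\sum_{k\ge0}k\,\mathbb Em_k^q.\tag{16}$$

Clearly $g\le G\le g+G_1$ and $u\le U\le(1+\rho)u$.

If $G<\infty$ at some $(p,h)$ with $p<p_1$, all these quantities are finite and continuous near that point, at fixed $\ell$. Indeed, $V_{0,k}\le\ell^cX_{1,k}$ shows that $\mathbb EV_{0,k}^q<1$ for some $k$. This persists nearby, and (15) then gives uniform exponential decay in $k$.

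### B. Upper bounds

Primes now refer to the scale $\Lambda\ell$, with an integer $\Lambda\ge3$ satisfying $|p|\ln^2\Lambda\le1$.

A $\Lambda\ell$-string splits uniquely into $r+1$ $\ell$-strings joined by $r$ loops longer than $\ell$. Such a loop advances by $d$ cells, with $1\le d\le\Lambda$. Its weight is at most $\ell^{-c}\omega_d$, where $\omega_d=\max(1,d-1)^{-c}$. Hence

$$X'_{0,K}\le\Lambda^{-c}\sum X_{j_0,k_0}\,\omega_{j_1-k_0}\,X_{j_1,k_1}\cdots X_{j_r,k_r}.\tag{17}$$

The sum runs over chains with $0\le j_0<\Lambda$ and $\lfloor k_r/\Lambda\rfloor=K$. The factors in each term involve disjoint cells, so they are independent. Put

$$\tau=\sum_{d\le\Lambda}\omega_d^q=\ln\Lambda+O(1),\qquad D_\Lambda=g-\frac1\Lambda\mathbb E\Big(\sum_{k=0}^{\Lambda-1}X_k\Big)^q\ge0 .$$

Apply $(x+y)^q\le x^q+y^q$ to (17), keeping the single-cell terms together. When $\tau G\le1/2$, summing the geometric series gives

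$$G'\le\Lambda^{-p}\Big[G-D_\Lambda+\frac{\tau G^2}{1-\tau G}\Big],\qquad U'\le\frac U{1-\tau G}.\tag{18}$$

The second bound comes from the same decomposition for strings issued from the origin.

For a chain of total displacement $n$, the sum of $K$ over the $\Lambda$ choices of $j_0$ equals $n$. For a chain issued from the origin, $K\le n/\Lambda$. Let $\tau_1=\sum_{d\le\Lambda}d\,\omega_d^q\le C\Lambda$. Weighting the chains by $n$ gives

$$G_1'\le\Lambda^{-1-p}\,\frac{G_1+\tau_1G^2}{(1-\tau G)^2},\qquad \rho'u'\le\frac1\Lambda\Big[\frac{\rho u}{1-\tau G}+\frac{U(\tau_1G+\tau G_1)}{(1-\tau G)^2}\Big].$$

As $u'\ge u$, there is a constant $C_0$ independent of $\Lambda$ such that

$$G_1'\le C_0\Big(\frac{G_1}\Lambda+G^2\Big),\qquad \rho'\le C_0\Big(\frac1\Lambda+G+G_1\Big)\rho+C_0(G+G_1).\tag{19}$$

We also use the decomposition with loops of unrestricted length. For $p>0$ one has $\sum_{d\ge1}\omega_d^q\le2+1/p$. So $G<p/4$ implies $\mathbb ER_\infty^q\le2U<\infty$. This is a block version of the fractional-moment criterion of [3]. By continuity of $G$ in $h$, the inequality $G<p/4$ cannot hold at $h_c$. Thus, for $0<p<p_1$,

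$$G<p/4\ \Longrightarrow\ b(\infty)\ge p,\qquad\text{and}\qquad G\ge p/4\ \text{ at }h=h_c.\tag{20}$$

With the cutoff of $R_t$, the factor $\omega_d$ becomes $\omega_de^{-(d-1)}$. Since also $R_t\ge Z(\ell)/e$, for $G$ small enough we have

$$u/e\le\mathbb ER_t^q\le2U.\tag{21}$$

### C. Lower bounds

Let $M=\Lambda^{4/q}$ and $\bar g=\mathbb E[X^q;X>M]$. If $g\le1$, then

$$g'\ge\Lambda^{-p}\big[g-D_\Lambda+(\ln\Lambda-C)\bar g^2\big],\qquad u'\ge u\big[1+(\ln\Lambda-C)\bar g\big].\tag{22}$$

For the first bound, keep only strings that visit one or two cells:

$$\Lambda^cX'_0\ge S+\sum_{j<k}\Pi_{jk},\qquad S=\sum_kX_k,\qquad \Pi_{jk}=\frac{X_jX_k}{(k-j+1)^c}.$$

Consider the disjoint events on which exactly the two cells $j,k$ exceed $M$. On such an event, $(S/\Pi_{jk})^q\le(\Lambda^{1+c}/M)^q\le1/\Lambda$. The pair therefore adds at least $(1-1/\Lambda)\Pi_{jk}^q$ to $S^q$. The other cells stay below $M$ with probability at least $1-\Lambda M^{-q}\ge1-1/\Lambda$. Finally, $\sum_{j<k}(k-j+1)^{-1-p}=\Lambda(\ln\Lambda+O(1))$.

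The second bound follows in the same way from

$$Z(\Lambda\ell)\ge Z(\ell)\Big[1+\sum_{d=1}^{\Lambda-1}(d+1)^{-c}X_d\Big],$$

using the events on which exactly one cell exceeds $M$.

To compare $\bar g$ with $g$, let $\chi(y)=\mathbb E(1-e^{-X/y})\le\min(1,gy^{-q})$. The identity $x^q=\frac q{\Gamma(1-q)}\int_0^\infty(1-e^{-x/y})y^{q-1}dy$ gives

$$D_\Lambda=\frac q{\Gamma(1-q)}\int_0^\infty\vartheta(y)\,y^{q-1}dy,\qquad \vartheta=\chi-\frac{1-(1-\chi)^\Lambda}\Lambda.\tag{23}$$

The function $\vartheta$ does not depend on $q$. It satisfies $\max(0,\chi-1/\Lambda)\le\vartheta\le\min(1,\Lambda\chi^2)$. Using (23) with $\Lambda^7$ in place of $\Lambda$,

$$g-\bar g\le C\int_0^M\chi(y)y^{q-1}dy\le C\big(D_{\Lambda^7}+\Lambda^{-3}\big).\tag{24}$$

### D. Reduction to single cells

The following lemma is proved in the Appendix.

**Lemma 2.** At $h=h_c$ and $p=0$, $G\to0$ as $\ell\to\infty$.

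Fix an integer $\Lambda_0\ge\max(3,4C_0)$. From now on $\ell$ is a power of $\Lambda_0$, and times $t$ are rounded accordingly.

**Lemma 3.** There is $\delta_0>0$ with the following property. For every $t_1$ there are $t_2\ge t_1$ and a neighbourhood of $(p,h)=(0,h_c)$ in which, if $t\ge t_2$ and $g(p,\cdot)\le2\delta_0$ on $[t_1,t]$, then

$$U(t)\le2u(t),\qquad G_1(t)\le2^{-n}+C\max_{0\le j\le n}g(p,t-j\ln\Lambda_0)^2\quad\text{whenever }n\ln\Lambda_0\le t-t_2.\tag{25}$$

*Proof.* At $(0,h_c)$, Lemma 2 and (19) give first $G_1\to0$ and then $\rho\to0$. By continuity, $G_1\le\delta_0$ and $\rho\le1$ at some time $t_2$, throughout a neighbourhood. If $\delta_0$ is small and $g\le2\delta_0$, then (19) gives $G_1'\le G_1/2+2C_0g^2$ and $\rho'\le\rho/2+4C_0\delta_0$. Both conditions are therefore preserved, and (25) follows by iteration. ∎

## V. Continuum limit

### A. Riccati equation

Consider sequences $N\to\infty$, $h\to h_c$ and $t_0\ge0$. We use the rescaled variables

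$$t=t_0+Ns,\qquad p=P/N.$$

We say that a real $P$ is *controlled* on an open interval $J\subset(0,\infty)$ if, for each compact subinterval, two conditions eventually hold:

- $Ng(P/N,t)$ is bounded on that subinterval;
- $g(P/N,t)\le\delta_0$ at all earlier times $t\ge t_1$, for a fixed $t_1$.

Splitting at $X=N^{-3/q_0}$ shows that, for fixed $P'\le P$,

$$g(P'/N,t)\le(1+o(1))\,g(P/N,t)+N^{-3}.\tag{26}$$

**Lemma 4.** Let $P_0$ be controlled on $J$. Along a subsequence, there is a locally finite positive measure $\mathcal D$ on $J$ with the following properties.

(a) Except at the atoms of $\mathcal D$, $Ng(P/N,t_0+Ns)\to\gamma(P,s)$, for $P=P_0$ and for complex $P$ with $\operatorname{Re}P<P_0$. The limit is analytic in $P$, satisfies $|\gamma(P,s)|\le\gamma(P_0,s)$, and solves

$$d\gamma=(\gamma^2-P\gamma)\,ds-d\mathcal D.\tag{27}$$

(b) For real $P$ and any times with $(t-t_0)/N\to s\in J$, the limit points of $Ng$ and $NG$ lie between $\gamma(P,s+)$ and $\gamma(P,s-)$.

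(c) For real $P$ and $s<s'$ in $J$, if $b(t_0+Ns)<p_1$, then eventually

$$\frac{b(t_0+Ns)-p}{b(t_0+Ns')-p}\asymp\exp\int_s^{s'}\gamma(P,r)\,dr,\tag{28}$$

with constants independent of $P,s,s'$ and of the sequence.

*Proof.* Let $\Lambda$ be the first power of $\Lambda_0$ above $N$. Cover a compact subinterval of $J$ by $O(N/\ln N)$ steps of length $\ln\Lambda$, and fix a real $P\le P_0$. By (26) and Lemma 3, $g=O(1/N)$ and $G=g+O(N^{-2})$.

Summing the first inequality in (18) over the steps shows that $\sum D_\Lambda=O(1/N)$. The same argument on seven interlaced sequences of steps gives $\sum D_{\Lambda^7}=O(1/N)$. By (24), also $\sum(g-\bar g)=O(1/N)$. Comparing (18) with (22) now gives

$$g'-g=(g^2-pg)\ln\Lambda-D_\Lambda+O(N^{-2})+O\Big(\frac{\ln N}N\Big)(D_\Lambda+g-\bar g).\tag{29}$$

The errors add up to $o(1/N)$. The theorems of Helly and Arzelà–Ascoli give a subsequential limit satisfying (27). Here $\mathcal D$ is the limit of the measure that assigns mass $ND_\Lambda$ to each step. Within a step, (18) with smaller $\Lambda$ shows that $g$ can increase by at most $o(1/N)$. This gives (b).

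The key point is that $\mathcal D$ does not depend on $P$. In (23), the region $|\ln y|>(5/q_0)\ln N$ contributes $O(N^{-3})$. In the remaining region, a bounded change of $P$ multiplies the integrand and the prefactor by $1+O(\ln N/N)$.

Extract a common subsequence for $P_0$ and for all rational $P<P_0$. Since $g$ is analytic in $p$ and $|g(p,t)|\le g(\operatorname{Re}p,t)$, Vitali's theorem and (26) complete (a).

Finally, the second inequalities in (18) and (22), together with $U\le2u$, give

$$\frac{u(t_0+Ns')}{u(t_0+Ns)}\asymp\exp\int_s^{s'}\gamma(P,r)\,dr.$$

By (21) and Lemma 1, $u\asymp1/(b-p)$. This proves (c). ∎

Equation (27) is the Laplace transform of the continuous Derrida–Retaux equation [9,12], with an unknown boundary flux $\mathcal D$. The same Riccati equation governs Weyl functions in Simon's inverse spectral theory [17], which suggests the linearization used next.

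### B. Solution

Exponential solutions of the Derrida–Retaux equation are well known [7,9,12]. We must show that the polymer selects them.

**Lemma 5.** Take $t_0=0$. Suppose that, for fixed $t_1$ and $C_1\ge1$,

$$g(0,t)\le C_1/t,\qquad 1/C_1\le t\,b(t)\le C_1\qquad(t_1\le t<N).$$

Then along a subsequence there is $z\in\mathbb R$ such that, with $B(s)=\mathcal B(zs^2)/s$,

$$Nb(Ns)\to B(s),\qquad Ng(P/N,Ns)\to\frac{-B'(s)}{B(s)-P}.\tag{30}$$

This holds locally uniformly in $s>0$ with $zs^2<4\pi^2$, for rational $P<B(s)$. The same limit holds for $NG$.

*Proof. Small times.* Apply (12) with $H=t$, and use (26) for negative $P$. We find $g(P/N,t)\le C/t$ for $t_1\le t<N/2$, as long as $Pt/N\le1/(2C_1)$. After a diagonal extraction, each rational $P$ has a maximal interval of control $(0,s_P)$, with $s_P>0$, on which Lemma 4 applies. Put $s_*=\sup_Ps_P$.

For $s<1/2$ and complex $P$ with $|P|s\le1/(4C_1)$, we have $|\gamma(P,s)|\le C/s$. The Schwarz lemma then gives $|\gamma(P,s)-\gamma(0,s)|\le C|P|$. We may therefore define, for small $s$,

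$$\phi(P,s)=\exp\Big[\int_s^{1/4}\gamma(0,r)\,dr-\int_0^s\big(\gamma(P,r)-\gamma(0,r)\big)dr\Big],$$

and continue it by $\phi'=-\gamma\phi$. In this proof, primes denote derivatives in $s$. Equation (27) becomes linear:

$$d\phi'+P\phi'\,ds=\phi\,d\mathcal D.\tag{31}$$

With $k(r)=(1-e^{-Pr})/P$, its integral form is

$$\phi(s)=\phi(s_0)+\phi'(s_0)k(s-s_0)+\int_{s_0}^sk(s-r)\phi(r)\,\mathcal D(dr).$$

Starting from a sufficiently small $s_0$, this extends $\phi(\cdot,s)$ to an entire function of $P$, for every $s<s_*$.

*Polynomial growth.* Fix $s<s_*$ and a rational $P_0\le0$ with $s<s_{P_0}$. Constants in this step may depend on $s$. For large $|P|$, choose a non-atom $s_0\asymp1/|P|$ with $|P|s_0\le1/(4C_1)$. Then

$$|\phi(P,s_0)|\le|P|^C,\qquad|\phi'(P,s_0)|\le C|P|\,|\phi(P,s_0)|.$$

If $\operatorname{Re}P<P_0$, then $|\gamma(P,r)|\le\gamma(P_0,r)\le C/r$ on $(0,s]$. Hence $|\phi(P,s)|\le|\phi(P,s_0)|(s/s_0)^C$.

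If $\operatorname{Re}P\ge P_0$, then $|k|\le C/|P|$. Equation (27) at $P_0$ gives $\mathcal D((s_0,s])\le C|P|$. Gronwall's inequality yields $|\phi(P,s)|\le C|\phi(P,s_0)|$.

By Liouville's theorem, $\phi(\cdot,s)$ is a polynomial.

*The degree is one.* For rational $P$ and sufficiently small $s_0$, Eq. (28) at $P=0$ gives

$$\phi(P,s_0)\asymp\phi(0,s_0)\asymp1/s_0\asymp Nb(Ns_0)-P.$$

Applying (28) between $s_0$ and $s<s_P$, we find that eventually

$$\phi(P,s)\asymp Nb(Ns)-P,\tag{32}$$

with constants independent of $P$ and $s$. Letting $P\to-\infty$ shows that the degree is one.

Write $\phi=\alpha(s)(B(s)-P)$, with $\alpha>0$. The coefficients of $P^2$, $P$ and $1$ in (31) give in turn

$$\alpha'=0,\qquad d\mathcal D=-B'ds,\qquad B''=-BB'.$$

Thus $2B'+B^2=-z$ is constant. Since $\phi(0,s)\asymp1/s$, we have $B(0+)=\infty$. Hence $B(s)=\mathcal B(zs^2)/s$.

*Range of validity.* On $(0,s_P)$ we have $B>P$ and $\gamma(P,s)=-B'/(B-P)$. Suppose that $s_P<\infty$ and $B(s_P-)>P$. Then $\gamma(P,s)$ stays bounded as $s\uparrow s_P$. Iterating (18) with $\Lambda=\Lambda_0$ keeps $NG$ bounded for a further rescaled time depending only on this bound and on $P$. This contradicts maximality. So $s_P$ is the time at which $B$ reaches $P$.

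Letting $P\uparrow B(s)$ in (32) gives $Nb(Ns)\to B(s)$. Local uniformity follows from the monotonicity of $b$ and from Lemma 4(b). ∎

## VI. Statistics of the free energy at the critical point

In Sections VI A and VI B we take $h=h_c$.

### A. Relations between $g$ and $b$

Consider a sequence for which $P=0$ is controlled on $(0,\infty)$, and pass to the limit of Lemma 4. Write

$$\gamma(s)=\gamma(0,s),\qquad\beta(s)=\limsup Nb(t_0+Ns).$$

There is a constant $K_0$, independent of the sequence, such that at every non-atom $s$ and for $\delta>0$,

$$\gamma(s)\le\delta\ \Longrightarrow\ \beta(s+1/\delta)\le K_0\delta.\tag{33}$$

Suppose not. Put $p=K_0\delta/N$ and $t=t_0+Ns$. Along a subsequence, (12) with $H=1/p$ gives $g(p,t')\le e\,g(0,t')+Cp$ for all $t'\le t$. By Cauchy–Schwarz, $g(p/2,t')^2\le g(0,t')\,g(p,t')$. Lemma 3 therefore applies at $p/2$, and

$$NG(p/2,t)\le\delta\sqrt{e+CK_0}+o(1).$$

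But (20) requires $NG(p/2,t)\ge K_0\delta/8$. This is a contradiction for large $K_0$.

In the other direction, (13) gives $\gamma(s)\le e\,\gamma(-\eta,s)+C\eta$ for every $\eta>0$. Apply (28) at $P=-\eta$ and use $b\ge0$. Whenever $\beta(s)<\infty$,

$$\int_s^{s+1/\eta}\gamma\le C+C\ln\big(1+\beta(s)/\eta\big).\tag{34}$$

### B. Moments of the partition function

We first prove that $g(0,t)\le C/t$. Take a sequence with $g(0,t)\le1/N$ for all $t\ge t_0$. Then $\gamma\le1$, and $\beta(2)\le K_0$ by (33).

Let $K$ be large. By (34) with $\eta=1/K$, there is a non-atom in $[2,2+K]$ at which $\gamma\le\delta:=C\ln K/K$. By (33), $\beta\le K_0\delta$ beyond $2+K+1/\delta$. Hence (34) with $\eta=\delta$ gives

$$\int_{s-1/\delta}^s\gamma\le C\qquad(s\ge2+K+2/\delta),$$

with $C$ independent of $K$.

On the other hand, (27) gives $d\gamma\le\gamma^2ds$, so that $1/\gamma(s-r)\le r+1/\gamma(s)$. The integral is therefore at least $\ln(1+\gamma(s)/\delta)$. Thus $\gamma(s)\le C\delta\le1/3$ for such $s$, once $K$ is fixed large enough.

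This holds for every sequence. By Lemma 4(b), there are then constants $K_1$ and $N_0$ such that, for $N\ge N_0$ and any $t_0$,

$$\sup_{t\ge t_0}g(0,t)\le\frac1N\ \Longrightarrow\ \sup_{t\ge t_0+K_1N}g(0,t)\le\frac1{2N}.$$

Lemma 2 allows us to start this induction, and iterating gives $g(0,t)\le C/t$. Then (33) with $t_0=0$ gives $b(t)\le C/t$.

For the lower bound on $b$, put $y(N)=Nb(N)$. It is positive, because $\lambda(1/c)=0$ and $\lambda$ is continuous. By (28) with $t_0=0$,

$$b(N)\le C\,b(KN)\exp\int_1^K\gamma.$$

If $y(N)\le1/K$, then (34) bounds the integral independently of $K$. For a fixed large $K$ and all large $N$, this gives $y(KN)\ge2y(N)$. If instead $y(N)>1/K$, the bound $\gamma(s)\le C/s$ gives $y(KN)\ge c_K>0$. Therefore $y(KN)\ge\min(2y(N),c_K)$, and $\liminf t\,b(t)>0$.

Lemma 5 now applies to every sequence $N\to\infty$. Its limit satisfies $B(s)\asymp1/s$ on all of $(0,\infty)$, which forces $z=0$. Consequently

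$$t\,b(t)\to2,\qquad t\,g(0,t)\to1\qquad(h=h_c).\tag{35}$$

By (5) and (10), this is Eq. (1).

### C. Large deviations of the free-energy density

For $h$ near $h_c$ we have $\lambda(q_1)>0$. We claim that, for $0<x<\lambda(q_1)/q_1$,

$$I(x)=\max_{0\le q\le q_1}\,[qx-\lambda(q)].\tag{36}$$

Markov's inequality gives the upper bound on the probability. For the lower bound, $\ln Z(L)$ dominates a sum of $\lfloor L/n\rfloor$ independent copies of $\ln Z_n$. By Cramér's theorem, the rate is at most

$$\sup_{q\ge0}\big[qx'-n^{-1}\ln\mathbb EZ_n^q\big]\qquad\text{for any }x'>x.$$

Along $n=2^j$, the bracket decreases to $qx'-\lambda(q)$, uniformly on $[0,q_1]$ by Dini's theorem. For $x'$ close to $x$ it is eventually negative at $q_1$. By concavity, larger $q$ do not contribute. Letting $x'\downarrow x$ proves (36).

For $x=e^{-t}$, Eq. (36) reads $cI(x)/x-1=\max_p[p-c\lambda(q)e^t]$. Fix a small $\eta>0$. At $p=b((1+\eta)t)$, the subtracted term is $O(e^{-\eta t})$. At $p=b((1-\eta)t)$, it is of order $e^{\eta t}$. By concavity the maximum is attained below the latter value of $p$. Hence

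$$b((1+\eta)t)-O(e^{-\eta t})\le\frac{cI(x)}x-1\le b((1-\eta)t).\tag{37}$$

Together with (35), and letting $\eta\to0$, this gives (6). Theorem 1 is proved.

## VII. Statistics of the free energy on the two sides of the transition

### A. Crossover scale

For $h>h_c$, Eq. (10) gives $b(\infty)<0$. For $h<h_c$ we have $b(\infty)>0$. Indeed, $1/(1+b(\infty))$ is convex in $h$ and equals $1$ at $h_c$. It is smaller than $1$ for very negative $h$, where $\mathbb Ew^{q_1}\sum_l\Omega(l)^{q_1}<1$ implies $\lambda(q_1)=0$.

By (35), there is a time beyond which

$$|t\,b(t)-2|<1/2,\qquad|t\,g(0,t)-1|<1/2$$

hold at $h_c$. For $h\ne h_c$, let $N(h)$ be the first later time at which one of these inequalities fails. It is finite. It tends to infinity as $h\to h_c$, because $b(t)$ and $g(0,t)$ are continuous in $h$ at fixed $t$.

Apply Lemma 5 with $N=N(h)$. The failure at $s=1$ shows that $z\ne0$. Since $b$ is monotone in $h$, $z$ has the sign of $h-h_c$.

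### B. Delocalized phase

For $z<0$, $B(s)$ decreases to $\sqrt{-z}$, so $\limsup Nb(\infty)\le\sqrt{-z}$. For rational $0<P<\sqrt{-z}$, the limit of $NG$ in (30) tends to zero as $s\to\infty$. The criterion (20) then gives $b(\infty)\ge P/N$. Since $b(\infty)=cq_*-1$, we conclude that $N^2\Delta(h)\to z$.

Lemma 1 at $t=\infty$ shows that $\mathbb EZ(\infty)^q$ is finite exactly for $q<q_*$.

### C. Localized phase

For $z>0$, $B(s)$ changes sign at $s=\pi/\sqrt z$. By (5), $-\ln\lambda(1/c)\sim N\pi/\sqrt z$. Again $N^2\Delta(h)\to z$.

### D. Scaling in the critical region

Let $h\to h_c$ and $t\to\infty$ with $t^2\Delta(h)\to z_0<4\pi^2$.

If $z_0\ne0$, then along subsequences $t/N(h)\to s$ with $zs^2=z_0$. Equation (30) gives $t\,b(t)\to\mathcal B(z_0)$.

If $z_0=0$, then $t/N(h)\to0$, with the convention $N(h_c)=\infty$. Apply Lemma 5 with $t$ in place of $N$. The limit obeys $|sB(s)-2|\le1/2$ for all $s$, so it equals $2/s$.

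This proves the first part of (8). The second part follows from (37).

It remains to relate $\Delta$ to $h-h_c$. For small $v\ne0$, let $\Sigma(v)=\Delta(h_c+v)/v>0$. Given $v>0$, take $v_1<v_2$ among $\pm v$ and $\pm v/2$. Choose $t$ so that $t^2\max_i|\Delta(h_c+v_i)|=\eta$, with $\eta$ small. Since $\mathcal B(z)=2-z/6+O(z^2)$, Eq. (8) gives, as $v\to0$,

$$\frac t{1+b(t)}\Big|_{h_c+v_i}-\frac t{1+b(t)}\Big|_{h_c}=\frac{t^2\Delta(h_c+v_i)}6+O(\eta^2)+o(1).$$

The left side is the increment of a convex function of $h$. Comparing its two chord slopes gives

$$\Sigma(v_1)\le\Sigma(v_2)+(C\eta+o(1))\max_i\Sigma(v_i).$$

As $\eta$ is arbitrary, $\Sigma(v_1)\le(1+o(1))\Sigma(v_2)$. We use this three times along $v=2^{-n}$:

- the pair $(v/2,v)$ gives $\Sigma(v)\le v^{-o(1)}$;
- the pair $(-v,-v/2)$ gives $\Sigma(-v)\ge v^{o(1)}$;
- the pair $(-v,v)$ gives $\Sigma(-v)\le2\Sigma(v)$ for small $v$.

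Both slopes are therefore $v^{o(1)}$. Since $\Delta$ is monotone, $|\Delta(h)|=|h-h_c|^{1+o(1)}$. Theorem 2 is proved.

## VIII. Comparison with the Strong Disorder Renewal Approach

The construction of [8] was proposed as an approximation for strong disorder. The theorems show that its large deviation predictions are not the asymptotic behaviour of the model:

(i) Critical moments of order $q\le1/c$ do not grow exponentially. The rate function is linear at the origin, with slope $1/c$, instead of following a non-universal power law.

(ii) The tail index of the delocalized partition function tends to $1/c$ at the transition, instead of zero.

(iii) The scaling variable is $\Delta(h)\,t^2$, quadratic in the logarithm $t$ of the length scale, instead of linear. The associated length $1/\lambda(1/c)$ diverges as $\exp[(h-h_c)^{-1/2+o(1)}]$, which is the BKT form.

The predicted critical temperature $W/c$ for exponential energies is not exact either. By Section III A and (4), $f=0$ implies $\mathbb Ew^q\le1$ for all $q<1/c$. Hence $\mathbb Ew^{1/c}\le1$. At $T=W/c$ this moment is infinite, so the polymer is still localized, however small the fraction of attractive contacts.

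## IX. Conclusion

When disorder shifts the critical point, the upper large deviations of the Poland–Scheraga free energy near the transition follow a universal law. The order $1+b(t)$, in units of $1/c$, of the moment whose growth rate is about $e^{-t}$ obeys $2b'+b^2=-\Delta$ in the scaling limit. This equation yields the constant 2 at criticality and the cotangent scaling function around it.

We have determined $\Delta(h)$ only up to a factor $|h-h_c|^{o(1)}$, and we have not treated deviations below the typical free energy. It would be interesting to know whether the same scaling function governs the directed polymer problem of [14].

## Appendix: Proof of Lemma 2

Here $h=h_c$ and $q=1/c=2q_0$. We extend the weights $w_n$ to all $n\in\mathbb Z$.

### 1. Moments of order $q_0$

By (10) and Lemma 1, $\mathbb ER_\infty^{q_0}<\infty$. Therefore

$$\delta:=\mathbb E\Big(\sum_{n>\ell}Z_n\Big)^{q_0}\to0\qquad(\ell\to\infty).$$

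The variables $V_{0,1}$ and $V_{0,2}$ are dominated by shifted copies of $R_\infty$ and of $\sum_{n>\ell}Z_n$. Also $X_1\le2^c\sum_{n>\ell}Z_n$. By (15),

$$\mathbb EV_{0,k}^{q_0}\le C\delta^{\lfloor k/2\rfloor},\qquad\mathbb EX_{0,k}^{q_0}\le C\delta^{1+\lfloor k/2\rfloor}.\tag{38}$$

Let $\tilde V_{j,i}$ be the mirror image of $V$. It depends on the cells $j,\dots,i-1$, has the law of $V_{0,i-j}$, and satisfies $X_{j,k}\le\tilde V_{j,i}X_{i,k}$.

### 2. Maximal intervals

Call an interval of cells $[j,k]$ *maximal* if $X_{j,k}\ge X_{j',k'}$ for all its subintervals. Given any $[j,k]$, choose a subinterval $[j',k']$ with the largest weight. It is maximal, and

$$X_{j,k}/X_{j',k'}\le\min(1,\tilde V_{j,j'}V_{k',k}).$$

Hence $X_{j,k}^q\le X_{j',k'}^q(\tilde V_{j,j'}V_{k',k})^{q_0}$. The three factors are independent, and maximality depends only on the middle one. Summing with (38) gives

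$$G\le C\sum_{k\ge0}\mathbb E\big[X_{0,k}^q;\ [0,k]\text{ maximal}\big].\tag{39}$$

Fix a large $n_0$. The part of this sum where $X_{0,k}<e^{2(k+n_0)}$ is at most $\sum_ke^{2(k+n_0)}\mathbb EX_{0,k}^{q_0}$. This tends to zero by (38).

In the remaining part, there is a power of two $n\ge n_0$ with $k<n$ and $X_{0,k}\ge e^n$. It thus suffices to prove, uniformly in large $\ell$, that

$$Q_n:=\sum_{k<n}\mathbb E\big[X_{0,k}^q;\ [0,k]\text{ maximal},\ X_{0,k}\ge e^n\big]\le C/n.\tag{40}$$

Summing over dyadic $n$ then gives $\limsup G\le C/n_0$, with $n_0$ arbitrary.

### 3. Counting maximal intervals

Consider the block of cells $0,\dots,2n-1$. Call a maximal interval $[j,k]$ in this block, with $X_{j,k}\ge e^n$, *isolated* if:

- $V_{k,i}<1$ for all $i\ge k+2$, and $\tilde V_{i,j}<1$ for all $i\le j-2$;
- no interval of the block disjoint from $[j,k]$ has weight at least $e^n$.

These two conditions depend only on cells outside $[j,k]$. By (38) and Markov's inequality, they fail with probability at most $C\delta(1+ne^{-nq_0})$. This is at most $1/2$ for large $\ell$, uniformly in $n$.

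Two isolated intervals $[j,k]$ and $[j',k']$ must intersect. If $k'\ge k+2$, then (15) gives

$$X_{j',k'}\le X_{j',k}V_{k,k'}<X_{j',k},$$

contradicting the maximality of $[j',k']$. So their right endpoints differ by at most one, and likewise their left endpoints. There are thus at most four isolated intervals.

Each of them has weight at most $(2n)^cX^*$, where $X^*$ is the single-cell variable of the block at scale $2n\ell$. Summing over the $n$ starting cells $0\le j<n$, we obtain

$$\frac n2\,Q_n\le4\,(2n)\,\mathbb E\big[(X^*)^q;\ X^*\ge e^n(2n)^{-c}\big]\le C.$$

The last step is (11) with $p=0$ and $H=n/(2c)$. This proves (40), and with it Lemma 2. ∎
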